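# New G₂ and Spin(7) holonomy cones by tilting torus quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M=P/K$ be the quotient of a compact manifold by a free torus action. We show that a nondegenerate positive Einstein metric on $M$ persists when $K$ is tilted inside a larger torus of symmetries. In dimensions 6 and 7, an invariant real Killing spinor persists as well. This has two applications. First, the conical $G_2$ metrics over $\mathbb{CP}^3(p,p,q,q)$ predicted by Atiyah–Witten and Acharya–Witten exist whenever $p/q$ is close to $1$. Second, for every $k\ge1$ there are infinitely many smooth, simply connected, compact 7-manifolds with $b_2=k$ that are links of cones with holonomy Spin(7) and have connected isometry group exactly $T^3$.

## 1. Introduction

A Riemannian cone has holonomy in $G_2$ when its link is a nearly Kähler 6-manifold, and holonomy in Spin(7) when its link is a nearly parallel $G_2$-manifold [Bä]. We call the latter *proper* if the holonomy equals Spin(7). These cones model the singularities and conical ends of spaces with exceptional holonomy.

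Few constructions are known, and imposing a large symmetry group often excludes new examples. For instance, Reidegeld [R] shows that among the quotients $Q^{k,l,m}$ and $M^{k,l,0}$ only $Q^{1,1,1}$ and $M^{1,1,0}$ carry invariant $G_2$-structures, and that the resulting cohomogeneity one metrics have holonomy $SU(4)$. We also vary the torus by which one divides, but in directions that preserve the structure and may destroy homogeneity.

### G₂ cones

The known compact simply connected nearly Kähler 6-manifolds are four homogeneous spaces and two examples of Foscolo and Haskins [FH]. The standard orbifold examples are their finite quotients and twistor spaces of self-dual Einstein orbifolds.

In 2001, Atiyah–Witten [AtW, §3.7] and Acharya–Witten [AcW, §2.2] predicted a further family, as models for chiral fermions in M-theory. Write $(p,q)=r(p',q')$ with $p',q'$ coprime. Let $X_{p,q}$ be the cone over $\mathbb{CP}^3(p',p',q',q')/\mathbb Z_r$, where $\mathbb Z_r$ scales the first two coordinates. They predicted that $X_{p,q}$ has a conical metric of holonomy $G_2$. For $p=q$ this is a quotient of the cone over the homogeneous $\mathbb{CP}^3$ [BS], studied further in [ABS]. To our knowledge, existence was open for every $p\neq q$.

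**Theorem A.** *There is $\epsilon>0$ with the following property. If $w_1,\dots,w_4$ are positive integers with*
$$w_1+w_2=w_3+w_4,\qquad \max w_i<(1+\epsilon)\min w_i,$$
*then the orbifold $\mathbb{CP}^3(w_1,\dots,w_4)$ has a nearly Kähler structure whose cone has holonomy $G_2$.*

*Moreover, $X_{p,q}$ has a $U(2)$-invariant conical metric of holonomy $G_2$ whenever $1\le p/q<1+\epsilon$.*

For example, this covers $(p,q)=(q+1,q)$ for all large $q$. The constant $\epsilon$ is not explicit, and we do not settle the prediction for ratios far from $1$.

### Spin(7) cones

The previously known compact simply connected proper nearly parallel $G_2$-manifolds are:

- the homogeneous ones [FKMS];
- the squashed 3-Sasakian manifolds [GS, FKMS], which realise every $b_2$ [BGMR];
- a cohomogeneity one metric on $SO(5)/SO(3)$, recently found by Salamon and Singhal with computer assistance [SS].

All of these have a nonabelian Lie algebra of Killing fields.

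**Theorem B.** *For every $k\geq1$ there are infinitely many homotopy types of smooth, compact, simply connected 7-manifolds with $b_2=k$ that carry a proper nearly parallel $G_2$-structure whose isometry group has identity component $T^3$. For $k=1$ they can be chosen to be Eschenburg spaces, with metrics of positive sectional curvature.*

These metrics have cohomogeneity four. None of them is isometric to a metric in the list above.

### The tilting theorem

We normalise Einstein metrics by $\mathrm{Ric}=(n-1)g$. An *infinitesimal Einstein deformation* is a symmetric 2-tensor $h$ with
$$\operatorname{tr}h=0,\qquad\delta h=0,\qquad\nabla^*\nabla h=2\mathring Rh .$$
Here $R_{abcd}=\langle R(e_a,e_b)e_c,e_d\rangle$ and $(\mathring Rh)_{ab}=R_{eabf}h_{ef}$, so that $\mathring Rg=\mathrm{Ric}$. Repeated frame indices are summed.

Let a compact connected Lie group $G$ act effectively on a compact connected manifold $P$. Let $K\subset G$ be a central $k$-torus that acts freely, and let $M=P/K$ have dimension $n\ge3$. Write $\mathfrak k$ for the Lie algebra of $K$ and $\mathfrak z$ for that of the centre of $G$.

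A *tilt* is a linear map $s:\mathfrak k\to\mathfrak z$ close to the inclusion $s_0$. The vector fields generated by $s(\mathfrak k)$ span a foliation $\mathcal F_s$ of $P$ of codimension $n$. If $s(\mathfrak k)$ is the Lie algebra of a closed subtorus $K_s$, the leaf space is the compact orbifold $M_s=P/K_s$, and $G$-invariant transverse structures descend to it.

**Theorem C.** *Let $g_0$ be a $G$-invariant metric on $M$ with $\mathrm{Ric}=(n-1)g_0$ and no nonzero $G$-invariant infinitesimal Einstein deformation. For all $s$ sufficiently close to $s_0$:*

1. *$\mathcal F_s$ has a $G$-invariant transverse metric $g_s$ with transverse Ricci tensor $(n-1)g_s$. As $s\to s_0$, this metric, its curvature and all covariant derivatives of its curvature converge uniformly to those of $g_0$.*
2. *If $g_0$ comes from a $G$-invariant nearly Kähler structure ($n=6$) or nearly parallel $G_2$-structure ($n=7$), then $g_s$ comes from a $G$-invariant transverse structure of the same kind.*
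3. *If in addition the cone over $M$ has holonomy $G_2$, respectively Spin(7), then so do the cones over the local leaf spaces of $\mathcal F_s$.*

Tilting as a deformation of Riemannian foliations goes back to Haefliger and Salem [HS]; see also [CT]. The passage from $M$ to $M_s$ is an instance of Swann's twist [Sw]. The new point is that the Einstein and Killing spinor equations can be solved after tilting. We use the slice method for Einstein metrics [Be, Ch. 12] and Wang's idea of relating Einstein deformations to spinor-valued 1-forms [Wa].

## 2. Transverse geometry on a fixed manifold

Let $\pi:P\to M$ be the projection. Fix a $G$-invariant connection form $\theta\in\Omega^1(P,\mathfrak k)$ with curvature $F=d\theta$. Write $V^h$ for horizontal lifts and $Z^\#$ for the vector field generated by $Z\in\mathfrak z$. For $U\in\mathfrak k$ define
$$a_sU=\theta\big((sU)^\#\big),\qquad X_U=\pi_*(sU)^\#,\qquad Y_s(a_sU)=X_U .$$
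The function $a_s:M\to\operatorname{End}\mathfrak k$ equals the identity at $s_0$, so it is invertible for nearby $s$. Also $Y_{s_0}=0$.

The map
$$\Pi_s:TP\to\pi^*TM,\qquad \Pi_sZ=\pi_*Z-Y_s(\theta Z),$$
is onto and has kernel $T\mathcal F_s$. It identifies the normal bundle $Q_s$ of $\mathcal F_s$ with $\pi^*TM$, equivariantly under $G$. Thus $G$-invariant tensors on $Q_s$ are the same as $G$-invariant tensors on $M$.

These tensors are preserved by the fields $(sU)^\#$, so they descend to the local leaf spaces. Every local Riemannian identity therefore applies to them. From now on, "invariant" means $G$-invariant.

**Lemma 2.1.** *Let $g$ be an invariant metric on $M$, regarded as a transverse metric for $\mathcal F_s$.*

*(a) On invariant tensors, the transverse Levi-Civita connection acts as a metric connection $\nabla^s=\nabla^g+C_s(g)$ on $M$. The tensor $C_s(g)$ depends smoothly on $s$ and the pointwise value of $g$, and vanishes at $s_0$.*

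*(b) The transverse curvature differs from the curvature of $(M,g)$ by a term that depends smoothly on $s$ and the 1-jet of $g$, and vanishes at $s_0$.*

*(c) Suppose $M$ is oriented, and put $\mu_s=(\det a_s)^{-1}\mathrm{vol}_g$. Then $\int_M\operatorname{tr}(\nabla^sV)\,\mu_s=0$ for every invariant vector field $V$.*

*Proof.* The Levi-Civita connections of the local leaf spaces pull back to an invariant metric connection $\nabla^Q$ on $Q_s$. It satisfies
$$\nabla^Q_Z\Pi_sW-\nabla^Q_W\Pi_sZ=\Pi_s[Z,W].\tag{1}$$
Define $\nabla^s$ by $\pi^*(\nabla^s_VW)=\nabla^Q_{V^h}\pi^*W$. This is a metric connection on $M$, and by (1) its torsion is $Y_s\circ F$. The Koszul formula gives (a).

Equation (1) also gives $\nabla^Q_{(sU)^\#}\pi^*V=\pi^*[X_U,V]$. Since $(sU)^\#=X_U^h+(a_sU)^\#$, we obtain
$$\nabla^Q=\pi^*\nabla^s+A_s(\theta),\qquad A_s(a_sU)V=[X_U,V]-\nabla^s_{X_U}V .$$
On horizontal vectors the curvature of $\nabla^Q$ is therefore $R^{\nabla^s}+A_s(F)$. This proves (b).

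For (c), put $\theta_s=a_s^{-1}\theta$. It is invariant and satisfies $\theta_s((sU)^\#)=U$, so $d\theta_s$ is basic for $\mathcal F_s$. Let $\nu$ be the transverse volume form and $\beta=\iota_V\nu$. Each form $\beta\wedge d\theta_s^i$ is basic of degree $n+1$, so it vanishes. Hence
$$d(\beta\wedge\theta_s^1\wedge\dots\wedge\theta_s^k)=\operatorname{tr}(\nabla^sV)\,\nu\wedge\theta_s^1\wedge\dots\wedge\theta_s^k .$$
Apply Stokes' theorem on $P$ and integrate along the fibres of $\pi$. ∎

## 3. The Einstein equation

We prove Theorem C(1). Using transverse curvatures, define
$$E(s,g)=\mathrm{Ric}_s(g)-\tfrac12\,\mathrm{scal}_s(g)\,g+\tfrac12(n-1)(n-2)\,g .$$
Since $n\geq3$, the equation $E=0$ is equivalent to $\mathrm{Ric}_s(g)=(n-1)g$. The Bianchi identity on local leaf spaces gives
$$\delta_{s,g}E(s,g)=0,\tag{2}$$
where $\delta_{s,g}$ is the divergence defined by $\nabla^s$ and $g$. In this section, operators without subscripts refer to $g_0$.

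Let $\mathcal S^m$ be the space of invariant symmetric 2-tensors of class $C^{m,\alpha}$. For $m\ge1$ there is the Berger–Ebin splitting $\mathcal S^m=\ker\delta\oplus\operatorname{im}\delta^*$. Let $\mathrm{pr}$ be the projection onto $\ker\delta$.

Let $L$ be the linearisation at $g_0$ of $g\mapsto E(s_0,g)$, as an operator on all symmetric 2-tensors on $M$. Up to sign, $L$ is the Hessian of the diffeomorphism-invariant functional $\int(\mathrm{scal}-(n-1)(n-2))\,\mathrm{vol}$ at a critical point. So $L$ is formally self-adjoint and $\delta L=0$.

If $\delta h=0$ and $f=\operatorname{tr}h$, the variation formula for the Ricci tensor [Be, 1.174] gives
$$2Lh=\nabla^*\nabla h-2\mathring Rh-\nabla df-\big(\Delta f-(n-1)f\big)g_0,\tag{3}$$
$$2\operatorname{tr}Lh=(2-n)\big(\Delta f-(n-1)f\big).\tag{4}$$

**Lemma 3.1.** *The map $L:\mathcal S^3\cap\ker\delta\to\mathcal S^1\cap\ker\delta$ is an isomorphism.*

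*Proof.* Put $\tilde L=L+\delta^*\delta$. If $\delta\tilde Lh=0$, then $\delta\delta^*\delta h=0$, and integrating by parts twice gives $\delta h=0$.

The same argument on symbols shows that an element $h$ of the kernel of the symbol of $\tilde L$ at $\xi\ne0$ satisfies $h(\xi,\cdot)=0$. By (3) it then satisfies
$$|\xi|^2h+f\,\xi\otimes\xi-|\xi|^2fg_0=0 .$$
Taking the trace gives $f=0$, and so $h=0$. Thus $\tilde L$ is elliptic. It is also self-adjoint and $G$-equivariant.

Suppose $h$ is invariant and $\tilde Lh=0$. Then $\delta h=0$ and $Lh=0$, so $\Delta f=(n-1)f$ by (4). Lichnerowicz's bound $\lambda_1\ge n$ gives $f=0$. By (3), $h$ is an infinitesimal Einstein deformation, so $h=0$.

Hence $\tilde L:\mathcal S^3\to\mathcal S^1$ is an isomorphism. By the first paragraph, its inverse preserves $\ker\delta$. ∎

By Lemma 2.1, the map $(s,h)\mapsto\mathrm{pr}\,E(s,g_0+h)$ is smooth near $(s_0,0)$. The implicit function theorem gives $h_s\in\mathcal S^3\cap\ker\delta$, tending to $0$ as $s\to s_0$, such that $g_s=g_0+h_s$ satisfies
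$$E_s:=E(s,g_s)\in\operatorname{im}\delta^* .$$

The operator $\delta\delta^*$ is elliptic and has the same kernel as $\delta^*$. Hence $\|E\|_{C^{1,\alpha}}\le C\|\delta E\|_{C^{0,\alpha}}$ for all $E\in\operatorname{im}\delta^*$. With (2), this gives
$$\|E_s\|_{C^{1,\alpha}}\le C\|(\delta-\delta_{s,g_s})E_s\|_{C^{0,\alpha}}\le o(1)\,\|E_s\|_{C^{1,\alpha}} .$$
So $E_s=0$ for $s$ near $s_0$.

Finally, $g_s$ solves the quasilinear system $E(s,g)+\delta^*\delta(g-g_0)=0$, which is uniformly elliptic near $(s_0,g_0)$. Schauder estimates show that $g_s$ is smooth and that $g_s\to g_0$ in $C^\infty$. Lemma 2.1 then gives convergence of the transverse curvature and its derivatives. This proves Theorem C(1).

## 4. The Killing spinor

Let $n\in\{6,7\}$. We use the real spinor bundle $S$ of rank 8. Clifford multiplication $\gamma_a$ by an orthonormal frame is skew-symmetric and satisfies $\gamma_a\gamma_b+\gamma_b\gamma_a=-2\delta_{ab}$.

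A unit spinor $\varepsilon$ determines an $SU(3)$- or $G_2$-structure, whose defining forms are quadratic in $\varepsilon$. With suitable sign conventions, nearly Kähler and nearly parallel structures are those given by *Killing spinors* [Bä, FKMS]:
$$\nabla_a\varepsilon=\tfrac12\gamma_a\varepsilon .$$

For $n=7$, the spinors $\varepsilon,\gamma_1\varepsilon,\dots,\gamma_n\varepsilon$ form an orthonormal frame of $S$. For $n=6$ one adds $\varepsilon'=\gamma_1\cdots\gamma_6\,\varepsilon$, which satisfies $\nabla_a\varepsilon'=-\frac12\gamma_a\varepsilon'$.

Under the hypotheses of Theorem C(2), $G$ preserves the structure on $M$. It therefore acts on $S$ and fixes $\varepsilon$. Let $D=\gamma_c\nabla_c$ denote the Dirac operator, on spinors or on spinor-valued 1-forms. Put $m=(n-2)/2$.

### 4.1 A vanishing theorem

**Proposition 4.1.** *Under the hypotheses of Theorem C(2), an invariant spinor-valued 1-form $\Theta$ on $(M,g_0)$ satisfying*
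$$\gamma_a\Theta_a=0,\qquad D\Theta=-m\,\Theta$$
*is zero.*

*Proof.* Write $R_{abcd}=\delta_{bc}\delta_{ad}-\delta_{ac}\delta_{bd}+W_{abcd}$, where $W$ is the Weyl tensor, and put $\mathcal W_{ab}=\frac14W_{abcd}\gamma_c\gamma_d$. The integrability condition of the Killing equation says that $\mathcal W_{ab}$ annihilates $\varepsilon$ and $\varepsilon'$. For skew-symmetric $A$ we have
$$[\tfrac14A_{cd}\gamma_c\gamma_d,\gamma_b]=A_{bd}\gamma_d .\tag{5}$$

Since $\gamma_a\Theta_a=0$, the Weitzenböck formula reads
$$D^2\Theta_a=\nabla^*\nabla\Theta_a+\tfrac{n(n-1)}4\Theta_a+\Theta_a+2\mathcal W_{ea}\Theta_e .$$
Substituting $D^2\Theta=m^2\Theta$ gives
$$\nabla^*\nabla\Theta_a=-\tfrac{3n}4\Theta_a-2\mathcal W_{ea}\Theta_e .\tag{6}$$

*Step 1: the components along $\varepsilon$ and $\varepsilon'$ vanish.* Suppose $\nabla_c\eta=\frac\sigma2\gamma_c\eta$ with $\sigma=\pm1$, and put $v_a=\langle\Theta_a,\eta\rangle$. By (6),
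$$\nabla^*\nabla v=-\tfrac{3n}4v+\sigma\langle D\Theta,\eta\rangle+\tfrac n4v=-\big(\tfrac n2+\sigma m\big)v .$$
The number $\frac n2+\sigma m$ equals $n-1$ or $1$. It is positive, so $v=0$. Therefore
$$\Theta_a=B_{ab}\gamma_b\varepsilon,\qquad B_{ab}=\langle\Theta_a,\gamma_b\varepsilon\rangle .$$

*Step 2: the symmetric part of $B$ vanishes.* The condition $\gamma_a\Theta_a=0$ gives $\operatorname{tr}B=0$. Contracting the Dirac equation with $\gamma_a$ gives $\nabla_a\Theta_a=0$. Using Step 1,
$$\nabla_aB_{ab}=\tfrac12\langle\Theta_a,\gamma_b\gamma_a\varepsilon\rangle=-\langle\Theta_b,\varepsilon\rangle=0,$$
$$\nabla_bB_{ab}=-\langle D\Theta_a,\varepsilon\rangle-\tfrac n2\langle\Theta_a,\varepsilon\rangle=0 .$$
Differentiating $\langle\Theta_a,\varepsilon\rangle=0$ gives $\langle\nabla_b\Theta_a,\varepsilon\rangle=-\frac12B_{ab}$. Now
$$\nabla^*\nabla B_{ab}=\langle\nabla^*\nabla\Theta_a,\gamma_b\varepsilon\rangle-\langle\nabla_c\Theta_a,\gamma_b\gamma_c\varepsilon\rangle+\tfrac n4B_{ab}.$$
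By (5) and (6), the first term is $-\frac{3n}4B_{ab}+2W_{eabf}B_{ef}$. The second term, including its sign, is
$$2\langle\nabla_b\Theta_a,\varepsilon\rangle-\langle D\Theta_a,\gamma_b\varepsilon\rangle=(m-1)B_{ab}.$$
Adding the three terms,
$$\nabla^*\nabla B_{ab}=2W_{eabf}B_{ef}-2B_{ab}.$$

The transpose of $B$ satisfies the same equation. For trace-free symmetric $h$ we have $(\mathring Rh)_{ab}=W_{eabf}h_{ef}-h_{ab}$. So the symmetric part of $B$ is an invariant infinitesimal Einstein deformation, and it vanishes by hypothesis.

*Step 3: the skew part of $B$ vanishes.* Since $\gamma_c\gamma_b\gamma_c=(n-2)\gamma_b$, the Dirac equation becomes
$$(\nabla_cB_{ab})\gamma_c\gamma_b\varepsilon=-(n-2)\Theta_a .$$
Differentiating $B_{bc}\gamma_b\gamma_c\varepsilon=0$ and using (5) gives
$$(\nabla_aB_{bc})\gamma_b\gamma_c\varepsilon=-2\Theta_a .$$
Let $H$ be the 3-form $H_{abc}=\nabla_aB_{bc}+\nabla_bB_{ca}+\nabla_cB_{ab}$. The last two identities and $\nabla_bB_{ab}=0$ imply
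$$H_{abc}\gamma_b\gamma_c\varepsilon=2(n-3)\Theta_a .$$
The endomorphism $\hat H=\frac16H_{abc}\gamma_a\gamma_b\gamma_c$ is symmetric, and $\gamma_a\hat H+\hat H\gamma_a=-H_{abc}\gamma_b\gamma_c$. Hence
$$2(n-3)|\Theta|^2=\langle\hat H\varepsilon,\gamma_a\Theta_a\rangle-B_{ab}\langle\hat H\gamma_a\varepsilon,\gamma_b\varepsilon\rangle .$$
The first term is zero by hypothesis. The second is zero because $B$ is skew and $\hat H$ is symmetric. So $\Theta=0$. ∎

### 4.2 Proof of Theorem C(2)

Identify $(TM,g_s)$ with $(TM,g_0)$ by the positive symmetric isometry. Then $S$ is also a $G$-equivariant spinor bundle for $g_s$, and $\pi^*S$ is one for $Q_s$. As in Section 2, invariant spinors descend to the local leaf spaces, and their transverse covariant derivative is given by the spin lift of $\nabla^s$. The resulting Dirac operators $D_s$ are elliptic operators on $M$, and their coefficients converge smoothly to those of $D$.

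All norms below are taken in $L^2(\mu_s)$. By Lemma 2.1(c), $D_s$ agrees with its formal adjoint on invariant spinors. The invariant spinors therefore have an orthonormal basis of eigenspinors of $D_s$. Since $\|(D_s+\frac n2)\varepsilon\|\to0$, there are invariant spinors $\psi_s$ with
$$\|\psi_s\|=1,\qquad D_s\psi_s=-(\tfrac n2+d_s)\psi_s,\qquad d_s\to0 .$$

Put $\Xi_a=\nabla^s_a\psi_s-\frac12\gamma_a\psi_s$. The transverse scalar curvature is $n(n-1)$. So the Lichnerowicz formula and Lemma 2.1(c) give
$$\|\Xi\|^2=d_s(d_s+n-1).\tag{7}$$
The transverse Einstein equation gives
$$(D_s\nabla^s\psi_s)_a=\nabla^s_aD_s\psi_s+\tfrac{n-1}2\gamma_a\psi_s .$$
We also have $D_s(\gamma_a\psi_s)=-\gamma_aD_s\psi_s-2\nabla^s_a\psi_s$. It follows that
$$\gamma_a\Xi_a=-d_s\psi_s,\qquad (D_s+m)\Xi_a=-d_s(\Xi_a+\gamma_a\psi_s).\tag{8}$$

Suppose $\Xi\neq0$ along a sequence $s\to s_0$, and put $\Theta_s=\Xi/\|\Xi\|$. By (7), $d_s/\|\Xi\|\to0$. By (8), both $\gamma_a(\Theta_s)_a$ and $(D_s+m)\Theta_s$ tend to zero in $L^2$.

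Elliptic estimates bound $\Theta_s$ in $H^1$. So a subsequence converges strongly in $L^2$ to a nonzero invariant limit. By elliptic regularity this limit is a smooth solution of the equations in Proposition 4.1, which is a contradiction.

Thus $\psi_s$ is an invariant transverse Killing spinor for all $s$ near $s_0$. It has constant length, so after rescaling it defines the required structure. ∎

### 4.3 Proof of Theorem C(3)

The cones in question are Ricci-flat, hence real analytic. Their holonomy algebras are therefore spanned by the curvature endomorphisms and their covariant derivatives at any one point [KN, II.10 and III.9]. On a cone, these tensors are universal expressions in the metric of the link, its curvature and the derivatives of its curvature.

On the cone over the compact manifold $M$, the derivatives up to some fixed order span a space of dimension 14, respectively 21, at every point. By part (1), the corresponding span for nearby $s$ has at least this dimension. By part (2), the holonomy lies in $G_2$, respectively Spin(7). So equality holds. ∎

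## 5. Proof of Theorem A

Take $P=S^7\subset\mathbb H^2$, with $Sp(2)$ acting on the left and $K=U(1)$ acting on the right. Give $M=\mathbb{CP}^3$ its $Sp(2)$-invariant nearly Kähler structure. We use two known facts.

- Its cone has holonomy $G_2$ [BS].
- Its metric has no infinitesimal Einstein deformations. This is due to Moroianu and Semmelmann [MS]; see also [Sc], which repairs one step of their argument.

So Theorem C applies with $G=(T^2\times K)/\{\pm1\}$, and also with $G=(U(2)\times K)/\{\pm1\}$. Here $T^2\subset U(2)\subset Sp(2)$ is the diagonal torus.

Write $\mathbf i,\mathbf j$ for the usual quaternions. For $z,z'\in\mathbb C$,
$$e^{\mathbf ia}(z+\mathbf jz')e^{\mathbf ic}=e^{\mathbf i(c+a)}z+\mathbf j\,e^{\mathbf i(c-a)}z' .$$
Thus $(a,b,c)\in\operatorname{Lie}(T^2\times K)$ acts on $\mathbb C^4$ with weights
$$(c+a,\;c-a,\;c+b,\;c-b).$$
Every weight vector $w$ with $w_1+w_2=w_3+w_4$ has this form. The tilt $s(1)=(a/c,b/c,1)$ tends to $s_0$ as $\max w_i/\min w_i\to1$. For integral $w$ it generates a circle, with quotient $\mathbb{CP}^3(w)$. This proves the first statement.

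For $w=(p',q',p',q')$ we have $a=b$. The tilt is then central in $U(2)\times K$, so we may use the larger group $G$. The centre of this group contains the group $\mathbb Z_r$ that scales the two coordinates of weight $p'$. The nearly Kähler structure therefore descends to the link of $X_{p,q}$, and it is $U(2)$-invariant. ∎

For coprime $p,q>1$, the link is singular along two 2-spheres, with isotropy groups $\mathbb Z_p$ and $\mathbb Z_q$. Each group lies in $SU(3)$ and fixes a tangent 2-plane, so it lies in $SU(2)$. The cone thus has loci of $A_{p-1}$ and $A_{q-1}$ singularities meeting at the vertex, as predicted in [AcW].

## 6. Proof of Theorem B

We tilt squashed toric 3-Sasakian manifolds. We must find nondegenerate starting points, find tilts with smooth quotients, and then determine the symmetry and topology of these quotients.

### 6.1 The starting manifolds

Let $N=k+2$ and $u=(u_1,\dots,u_N)$, with $u_j=(a_j,b_j)\in\mathbb R^2$. Call $u$ *admissible* if the $u_j$ are pairwise linearly independent, generate a lattice $\Gamma\subset\mathbb R^2$, and are primitive in $\Gamma$.

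Admissible configurations are dense in $(\mathbb R^2)^N$. Indeed, by the prime number theorem each $u_j$ can be approximated by a vector $L^{-1}(\pm\ell,\pm\ell')$, where $\ell\ne\ell'$ are primes and $L$ is large and independent of $j$.

For admissible $u$, let $K$ be the kernel of the homomorphism $T^N=\mathbb R^N/\mathbb Z^N\to\mathbb R^2/\Gamma$ given by $e_j\mapsto u_j$. It is a $k$-torus. Put
$$P=\big\{q\in S^{4N-1}\subset\mathbb H^N:\ \exists\,x,y\in\operatorname{Im}\mathbb H\text{ with }\bar q_j\mathbf iq_j=a_jx+b_jy\text{ for all }j\big\}.$$
The torus $T^N$ acts on $P$ on the left, and $Sp(1)$ acts on the right.

At a point of $P$, at most one $q_j$ vanishes. Since the $u_j$ are primitive, $K$ acts freely. The quotient $M=P/K$ is a toric 3-Sasakian 7-manifold [BGMR].

**Lemma 6.1.** *$P$ is 2-connected.*

*Proof.* Each set $\{q_j=0\}$ is a submanifold of codimension 4 in $P$. So it suffices to treat their complement $P^\circ$.

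The map $q\mapsto(x,y)$ makes $P^\circ$ a principal $T^N$-bundle over the complement $\Omega$ of $N$ disjoint 2-spheres in $S^5$. Its $j$th circle factor is the pull-back of the Hopf bundle by the map $a_jx+b_jy:\Omega\to\mathbb R^3\setminus\{0\}$.

The space $\Omega$ is simply connected. By Alexander duality, $\pi_2(\Omega)=H_2(\Omega)$ is freely generated by $N$ small linking spheres. On the $j$th of these, the $j$th map has degree $\pm1$ and the others have degree $0$. Hence $\pi_2(\Omega)\to\pi_1(T^N)$ is an isomorphism. The homotopy sequence now shows that $P^\circ$ is 2-connected. ∎

We use the following results on a compact simply connected 3-Sasakian 7-manifold.

- **(F1)** Its third Betti number is zero [GS].
- **(F2)** Multiplying the metric by $1/5$ along the $Sp(1)$-orbits gives the *squashed* metric. It comes from a proper nearly parallel $G_2$-structure, which is invariant under $Sp(1)$ and all 3-Sasakian automorphisms [GS, FKMS].
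- **(F3)** The space of infinitesimal Einstein deformations of the squashed metric is isomorphic to the space of $Sp(1)$-invariant functions with $\Delta f=24f$, where $\Delta$ is the 3-Sasakian Laplacian. The isomorphism is a natural differential operator, so it commutes with 3-Sasakian automorphisms [NS, Theorem 1.1].

Let $g_0$ be the squashed metric on $M$, rescaled so that $\mathrm{Ric}=6g_0$. We will apply Theorem C with
$$G=T:=(T^N\times U(1))/\{\pm1\},\qquad U(1)\subset Sp(1).$$
This torus has dimension $k+3$ and contains $K$. It acts effectively on $P$, because $U(1)/\{\pm1\}$ rotates $(x,y)$ effectively and $T^N$ acts freely on $P^\circ$. Being abelian, it acts freely on a dense open subset of $P$.

### 6.2 Generic nondegeneracy

**Proposition 6.2.** *There is a dense open set $\mathcal U\subset(\mathbb R^2)^N$ such that, for admissible $u\in\mathcal U$, the metric $g_0$ has no nonzero $T$-invariant infinitesimal Einstein deformation.*

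*Proof.* By (F3), we must exclude the eigenvalue 24 on functions invariant under $T^N\times Sp(1)$. We first rewrite this eigenvalue problem on a fixed space. The calculation uses the standard description of toric hyperkähler metrics; compare [BD, CP].

*Step 1: reduction to a half-plane.* The map $q\mapsto\xi=\bar q\mathbf iq$ is a Riemannian submersion from $\mathbb H\setminus\{0\}$ onto the metric $|d\xi|^2/(4|\xi|)$. Its fibres have length $2\pi|\xi|^{1/2}$. Put
$$r_j=|a_jx+b_jy|,\qquad\Phi=\sum_j\frac{u_j\otimes u_j}{4r_j}.$$
Where all $r_j$ are nonzero, the cone over the 3-Sasakian manifold $M$ is therefore a Riemannian $T^2$-bundle over an open subset of $\mathbb R^2\otimes\mathbb R^3$, with base metric $\Phi\otimes\mathrm{Id}$.

The dual of the fibre metric is $4\Phi$, so the fibre area is a constant multiple of $(\det\Phi)^{-1/2}$. The volume measure of the cone thus pushes forward to a constant multiple of $\det\Phi\,dx\,dy$. The squared radius is $\sum r_j$.

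Invariant functions on $M$ are functions of
$$z=\eta+i\rho,\qquad\eta=\frac{x\cdot y}{|x|^2},\qquad\rho=\frac{|x\times y|}{|x|^2}.$$
Put
$$\ell_j=|a_j+b_jz|,\qquad\ell=\sum_j\ell_j,\qquad\mathcal D=\sum_{i<j}\frac{\det(u_i,u_j)^2}{\ell_i\ell_j}.$$
Then $r_j=|x|\ell_j$ and $\det\Phi=\mathcal D/(16|x|^2)$.

Identify the plane spanned by $x$ and $y$ with $\mathbb C$, so that $z=y/x$ and $dz=(dy-z\,dx)/x$. The derivatives of $z$ normal to this plane vanish by reflection symmetry. On the cone, therefore,
$$|\nabla f|^2=\frac{\Phi_{11}+2\eta\Phi_{12}+|z|^2\Phi_{22}}{|x|^2\det\Phi}\,|\nabla_zf|^2=\frac{4\ell}{|x|\,\mathcal D}\,|\nabla_zf|^2 .$$
Multiply this by the squared radius $|x|\ell$, and integrate the volume measure over $|x|\ell\le1$. On $M$ we obtain
$$|\nabla f|^2=\frac{4\ell^2}{\mathcal D}|\nabla_zf|^2,\qquad z_*\mathrm{vol}_M=\mathrm{const}\cdot\frac{\mathcal D}{\ell^4}\,\rho\,d\rho\,d\eta .\tag{9}$$

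*Step 2: transfer to $S^3$.* Regard $(\eta,\rho)$ as cylindrical coordinates on $\mathbb R^3\subset S^3$, with the round metric $(1+|z|^2)^{-2}g_{\rm Eucl}$. Put $t_j=|u_j|$. Then $\ell_j=t_jd_j\sqrt{1+|z|^2}$, where $d_j$ is the chordal distance to the point $-a_j/b_j$ of the axis $\mathbb R\cup\{\infty\}$. These $N$ points are distinct.

Put $\lambda=\sum t_jd_j$ and $c_{ij}=\det(u_i/t_i,u_j/t_j)$. Up to one common constant, (9) gives the Dirichlet and $L^2$ forms of $M$ as
$$\mathcal A_u(f)=4\int_{S^3}\frac{|\nabla f|^2}{\lambda^2},\qquad\mathcal B_u(f)=\int_{S^3}\frac{f^2}{\lambda^4}\sum_{i<j}\frac{t_it_jc_{ij}^2}{d_id_j}.\tag{10}$$

Let $\mathcal H$ be the space of rotationally invariant functions in $H^1(S^3)$. The function $\lambda$ is continuous and positive. The weight in $\mathcal B_u$ lies in $L^2(S^3)$ and has a positive lower bound. Since $H^1(S^3)$ embeds compactly in $L^4$, the form $\mathcal B_u$ is compact on $\mathcal H$, and $\mathcal A_u+\mathcal B_u$ defines an equivalent norm.

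Smooth functions compactly supported in the open half-plane are dense in $\mathcal H$. They are also dense in the invariant part of $H^1(M)$. In both cases the omitted set is a compact analytic set of codimension at least 2, and so has zero capacity.

The two spaces therefore coincide. Hence 24 is an invariant eigenvalue on $M$ exactly when the index-zero Fredholm operator
$$\mathcal L_u=\mathcal A_u-24\,\mathcal B_u:\mathcal H\to\mathcal H^*$$
is not invertible.

*Step 3: variation of $u$.* Formula (10) defines $\mathcal L_u$ for every configuration of pairwise independent vectors. The operator depends continuously on $u$, since $\lambda$ varies continuously in $C^0$ and the weight varies continuously in $L^2$. So the set $\mathcal U$ on which $\mathcal L_u$ is invertible is open.

To prove density, fix $u$ and replace $t_j$ by $\tau t_j$ for all $j\ge3$. By (10), the resulting family is analytic in $\tau$ on a complex neighbourhood of $[0,\infty)$.

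At $\tau=0$ it is the operator for the configuration $(u_1,u_2)$. For that configuration $K$ is trivial and $M$ is the unit sphere $S^7$. The eigenvalues of $S^7$ are $l(l+6)=0,7,16,27,\dots$, and 24 is not among them.

By the analytic Fredholm theorem, the family is invertible outside a discrete set of $\tau$. In particular it is invertible for values of $\tau$ arbitrarily close to $1$. ∎

Fix an admissible $u\in\mathcal U$. Theorem C now applies to every $k$-dimensional subtorus $K'\subset T$ whose Lie algebra $\mathfrak k'$ lies in a small neighbourhood $\mathcal N$ of $\mathfrak k$ in the Grassmannian $\mathrm{Gr}_k(\mathfrak t)$. We shrink $\mathcal N$ below as needed.

### 6.3 Smooth quotients

**Lemma 6.3.** *The Lie algebras of the $k$-dimensional subtori of $T$ that act freely on $P$ are dense in $\mathrm{Gr}_k(\mathfrak t)$.*

*Proof.* Only finitely many subgroups $\Sigma\subset T$ occur as stabilisers of points of $P$. Each meets $K$ trivially. So each acts effectively on $M$, fixing a point and preserving the $G_2$-structure. It thus embeds in $G_2$, and its dimension $d$ is at most 2.

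Let $\hat T$ and $\hat\Sigma$ denote character groups. A homomorphism $T\to T^3$ corresponds to a homomorphism $B:\mathbb Z^3\to\hat T$. Its kernel acts freely exactly when every induced map $B_\Sigma:\mathbb Z^3\to\hat\Sigma$ is onto. Let $A$ correspond to $T\to T/K\cong T^3$. Then every $A_\Sigma$ is onto.

Call $B$ *generic* if it has rank 3 and each map $A_\Sigma+\zeta B_\Sigma:\mathbb C^3\to\hat\Sigma\otimes\mathbb C$ is onto for every $\zeta\in\mathbb C$.

The non-surjective maps $\mathbb C^3\to\mathbb C^d$ form a variety that is empty or has codimension $4-d\ge2$. It does not contain $A_\Sigma$. So the directions of the lines through $A_\Sigma$ that meet it lie in a proper algebraic cone. Consequently, the Lie algebras of the kernels given by generic integral $B$ are dense in $\mathrm{Gr}_k(\mathfrak t)$.

Fix such a $B$. For each $\Sigma$, the $d\times d$ minors of $A_\Sigma+\zeta B_\Sigma$ are integer polynomials in $\zeta$ with no common complex zero. The ideal they generate in $\mathbb Z[\zeta]$ therefore contains a positive integer. Let $R$ be a positive common multiple of these integers and of the orders of the torsion subgroups of all the $\hat\Sigma$.

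Let $\nu$ be a multiple of $R$, and let $\ell$ be a prime.

- If $\ell\mid R$, then $A_\Sigma+\nu B_\Sigma\equiv A_\Sigma$ modulo $\ell$, so it maps onto $\hat\Sigma/\ell\hat\Sigma$.
- If $\ell\nmid R$, then $\hat\Sigma/\ell\hat\Sigma=\mathbb F_\ell^d$ and some minor is nonzero modulo $\ell$. So the map is again onto $\hat\Sigma/\ell\hat\Sigma$.

Hence $A_\Sigma+\nu B_\Sigma$ is onto $\hat\Sigma$, and the kernel given by $A+\nu B$ acts freely. As $\nu\to\infty$, the Lie algebra of its identity component converges to that of the kernel given by $B$. ∎

If $K'$ acts freely and $\mathfrak k'\in\mathcal N$, then $M'=P/K'$ is a smooth proper nearly parallel $G_2$-manifold. The torus $T/K'\cong T^3$ acts effectively on it. By Lemma 6.1, $M'$ is simply connected and $H_2(M')=\mathbb Z^k$.

### 6.4 The isometry group

**Lemma 6.4.** *There is a finite set $\Lambda\subset\hat T\setminus\{0\}$ with the following property. If $K'$ acts freely, $\mathfrak k'\in\mathcal N$, and no element of $\Lambda$ vanishes on $\mathfrak k'$, then $\mathrm{Isom}_0(M')=T/K'$.*

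*Proof.* Constants in this proof are independent of $K'$. By Theorem C(1), the curvature of $M'$ is uniformly bounded. A Killing field $V$ is a Jacobi field along each unit-speed geodesic, so $|V''|\le C\|V\|_\infty$ there. Interpolation gives $\|\nabla V\|_\infty\le C\|V\|_\infty$.

Each $Z\in\mathfrak t$ induces the Killing field $Z'=\Pi_sZ^\#$ on $M'$, and $\|Z'\|_\infty\le C|Z|$. If $V$ is a complex Killing field of $T$-weight $\chi$, then
$$|\chi(Z)|\,\|V\|_\infty=\|[Z',V]\|_\infty\le C_1|Z|\,\|V\|_\infty .$$
Let $\Lambda$ be the set of nonzero characters of norm at most $C_1$. Every weight that occurs vanishes on $\mathfrak k'$. Under our hypothesis all weights are therefore zero, so every Killing field commutes with $T/K'$.

Next we find a point with a 2-dimensional stabiliser. Choose $q\in P$ with $x,y\in\mathbb R\mathbf i$ and $q_1=0$. Each $q_j$ then lies in $\mathbb C$ or $\mathbb C\mathbf j$, so right multiplication by $U(1)$ at $q$ can be undone by $T^N$. The first circle of $T^N$ also fixes $q$. Hence a 2-torus $T_p\subset T/K'$ fixes the image $p\in M'$ of $q$. It acts on the tangent space as a maximal torus of $G_2$. Its fixed subspace is a line, namely the tangent line to the orbit of $T/K'$.

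Let $V$ be a Killing field on $M'$. It preserves the $G_2$-structure, because the parallel 4-forms on a cone of holonomy Spin(7) form a line.

Since $V$ commutes with $T_p$, the vector $V(p)$ is tangent to the orbit. After subtracting an element of $\operatorname{Lie}(T/K')$, we may assume $V(p)=0$. Then $\nabla V(p)$ lies in $\mathfrak g_2$ and commutes with $\operatorname{Lie}T_p$, so it lies in $\operatorname{Lie}T_p$. A Killing field is determined by its 1-jet at a point. Hence $V\in\operatorname{Lie}(T/K')$. ∎

### 6.5 Topology

**Lemma 6.5.** *For freely acting $K'$ with $\mathfrak k'\in\mathcal N$, the group $H^4(M';\mathbb Z)$ is finite. Its order tends to infinity along every sequence of distinct such $K'$.*

*Proof.* Since $P$ is 2-connected, the fibration $P\to M'\to BK'$ gives an exact sequence of integral cohomology groups
$$0\to H^3(M')\to H^3(P)\xrightarrow{\ \tau_{K'}\ }H^4(BK')=\mathrm{Sym}^2\hat K'\to H^4(M').$$
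By naturality, $\tau_{K'}$ is the fixed transgression $H^3(P)\to H^4(BT)=\mathrm{Sym}^2\hat T$, followed by restriction to $K'$. Over $\mathbb R$ it therefore depends continuously on $\mathfrak k'$.

By (F1) and Poincaré duality, $\tau_K$ is an isomorphism over $\mathbb R$. After shrinking $\mathcal N$, so is $\tau_{K'}$. Thus $b_3(M')=b_4(M')=0$, and $H^4(M')$ is finite.

Fix an inner product on $\mathfrak t$. By continuity, the covolume of the lattice $\operatorname{im}\tau_{K'}$ in $\mathrm{Sym}^2(\mathfrak k')^*$ has a positive lower bound. The covolume of $\mathrm{Sym}^2\hat K'$ is a constant multiple of $\mathrm{vol}(K')^{-(k+1)}$. Therefore
$$|H^4(M')|\ge|\operatorname{coker}\tau_{K'}|\ge c\,\mathrm{vol}(K')^{k+1}.$$
Only finitely many $k$-dimensional subtori of $T$ have volume below a given bound. ∎

### 6.6 Conclusion

The condition in Lemma 6.4 holds on a dense open subset of $\mathcal N$. By Lemma 6.3, this subset contains the Lie algebras of infinitely many freely acting subtori $K'$.

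The quotients $P/K'$ are smooth, simply connected, proper nearly parallel $G_2$-manifolds with $b_2=k$ and $\mathrm{Isom}_0=T^3$. By Lemma 6.5 they realise infinitely many homotopy types.

It remains to prove the last assertion, for $k=1$. Choose an admissible $u\in\mathcal U$ close to $((1,0),(0,1),(-1,-1))$. Then $\mathfrak k$ is spanned by a vector $(p_1,p_2,p_3)$ close to $(1,1,1)$, and
$$P=\Big\{q\in S^{11}:\sum_jp_j\,\bar q_j\mathbf iq_j=0\Big\}.$$

Write $q_j=z_j+z_j'\,\mathbf j$. The equation says that the vectors $(\sqrt{p_j}\,z_j)$ and $(\sqrt{p_j}\,z'_j)$ in $\mathbb C^3$ are orthogonal and have equal length. Normalising them identifies $P$ with $SU(3)$. Under this identification $(t,\zeta)\in T^3\times U(1)$ acts by
$$A\mapsto t\,A\operatorname{diag}(\zeta,\bar\zeta,\det t^{-1}).$$
So each smooth quotient $P/K'$ is an Eschenburg space.

At $(p_1,p_2,p_3)=(1,1,1)$, the manifold $M$ is the Aloff–Wallach space $N(1,1)$. Its squashed metric is normal homogeneous for $SU(3)\times SO(3)$ [AS, §8], and so has positive sectional curvature by Wilking's theorem [Wi].

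The level set $P$, the foliation generated by $\mathfrak k$, and the transverse squashed metric depend smoothly on the real parameters $p_j$. Hence $g_0$ has positive sectional curvature when $u$ is close enough to the chosen configuration; compare [D]. By Theorem C(1), so do the tilted metrics, once $\mathcal N$ is small enough. This completes the proof of Theorem B. ∎
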